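\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newfont{\cyrrlarge}{wncyr10}
\def\Sha{\mbox{\cyrrlarge Sh}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\Fp}{{\bf F}_p}
\newcommand{\Cp}{{\bf C}_p}
\newcommand{\Kinf}{K_\infty}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Ed}{\cE^\dagger}
\newcommand{\Esq}{\cE^{\rm sq}}
\newcommand{\cOE}{{\mathcal O}_{\cE}}
\newcommand{\Ain}{A^{\rm in}}
\newcommand{\Aout}{A^{\rm out}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\maps}{\longrightarrow}
\newcommand{\vp}{\varphi}
\newcommand{\sd}{\sqrt{d}}
\DeclareMathOperator{\ord}{ord}
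\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\cork}{corank}

\begin{document}

\title{Tate--Shafarevich Groups at Supersingular Primes\\ in $\Zp$-extensions with Unbounded Selmer Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the growth of the Tate--Shafarevich group of an elliptic curve $E/\Q$, at an odd supersingular prime with $a_p=0$, along every $\Zp$-extension of every number field. Nothing is assumed about the splitting of $p$ or about the Selmer ranks. Besides the main term $\mu^\pm p^n$ found by Iovita and Pollack, the formula contains a new term of size $O(n^2)$. We give a necessary and sufficient condition for this term to be absent, and under that condition we prove an exact formula of Iwasawa type. We then show that Iwasawa's formula is false in general and that the bound $O(n^2)$ is optimal. This happens for $X_0(14)$ along uncountably many $\Z_5$-extensions of $\Q(\zeta_{12})$.
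\end{abstract}

\section{Introduction}

Since the work of Kurihara \cite{Ku}, Perrin-Riou \cite{PR} and Kobayashi \cite{Ko} on the cyclotomic $\Zp$-extension of $\Q$, it has been known that Tate--Shafarevich groups at supersingular primes can obey a version of Iwasawa's class number formula, with constants that depend on the parity of the layer. Let $E/\Q$ be an elliptic curve and let $p$ be an odd prime of good reduction with $a_p=0$. (For $p\geq5$ this only says that $p$ is supersingular.) Given a $\Zp$-extension $\Kinf/K$ of a number field, with layers $K_n$, let $p^{e_n}$ be the order of $\Sha(E/K_n)[p^\infty]$ modulo its maximal divisible subgroup. The main theorem of Iovita and Pollack \cite[Theorem 7.15]{IP}, in the form reached at the end of its proof, gives
\begin{equation}\label{eq:iw}
e_n=\mu^\pm p^n+\lambda n+\nu^\pm\qquad(n\gg0,\ \ \pm=(-1)^n)
\end{equation}
with rational constants. It has two hypotheses. The first, (S), is that $p$ splits completely in $K$ and that the primes above it are totally ramified in $\Kinf$. The second, (B), is that the Selmer coranks are bounded.

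Many further cases of (\ref{eq:iw}) and of its analogues have been found since. With bounded ranks, Sprung \cite{Sp} allowed $a_p\ne0$, Lei and Lim \cite{LL} allowed mixed reduction in cyclotomic towers, and Isik and Lei treated anticyclotomic towers at inert primes \cite{IL1} and abelian varieties of $\GL_2$-type under (S) \cite{IL2}. With unbounded ranks there are results, under further hypotheses, for particular towers over imaginary quadratic fields. These include the work of Lei, Lim and M\"uller \cite{LLM} in the Heegner setting, of Burungale, Kobayashi and Ota and of M\"uller for CM curves (see \cite{Mu}), and of Kundu and M\"uller \cite{KM} for split prime towers. One is led to expect that (\ref{eq:iw}) always holds.

We will remove both (S) and (B), and we will see that this expectation is wrong. The law that holds in every $\Zp$-extension is
\begin{equation}\label{eq:main}
e_n=\mu^\pm p^n-\sum_i\max\Big(0,\frac n2-s_i^\pm\Big)+O(n),
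\end{equation}
where the sequences $(s_i^\pm)$ grow at least linearly, so that the sum is $O(n^2)$ (see Theorem \ref{thm:growth}). There are exactly two possibilities. Either the sum is empty and (\ref{eq:iw}) holds with no error term, or the sum grows faster than any multiple of $n$ and no formula $\mu p^n+\lambda n+\nu$ is valid for infinitely many $n$.

The source of the new term is local. Over $\Qp$ the plus/minus conditions of \cite{Ko,IP} are submodules of the local Iwasawa cohomology. The same is true in the self-dual situations of \cite{BKO,BKNO}. In section \ref{sec:local} we construct plus/minus conditions for any ramified $\Zp$-extension of any $p$-adic field, using Tate's normalized traces \cite{Ta}. In this generality their coefficients are only overconvergent Laurent series, and need not lie in the fraction field of the Iwasawa algebra $\Lambda$.

This does not affect the shape of the formula for one character at a time. It matters when the characters are put together, and in section \ref{sec:index} we compute the resulting indices. The $s_i^\pm$ arise there as the valuations of the elementary divisors of a Hankel matrix formed from principal parts.

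In section \ref{sec:growth} we prove (\ref{eq:main}). We also show that (\ref{eq:iw}) holds if and only if the sum $S^++S^-$ of two Selmer spaces is defined over $\Lambda$. In particular, either one of (S) and (B) suffices for (\ref{eq:iw}) (see Corollary \ref{cor:exact}).

Finally, in section \ref{sec:example}, we differentiate the plus/minus conditions with respect to the $\Zp$-extension. This produces towers in which (\ref{eq:iw}) fails and in which the sum in (\ref{eq:main}) exceeds a positive multiple of $n^2$ infinitely often (see Theorem \ref{thm:example} and Corollary \ref{cor:14}).

We do not treat $p=2$, or $p=3$ with $a_3\neq0$. Nor do we identify our constants with the invariants of a $p$-adic $L$-function, as is done in \cite{IP} under (S) and (B).

\section{Preliminaries}

We keep $E$, $p$ and $\Kinf/K$ as above, and put $T=T_pE$ and $V=T\otimes\Qp$. Let $\eta:G_K\to\Zp$ be a surjection cutting out $\Kinf$. The group $G_K$ acts on $\Lambda=\Zp[[X]]$, and on all $\Lambda$-algebras, through $(1+X)^\eta$. Set
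$$
\omega_n=(1+X)^{p^n}-1,\quad \Phi_0=X,\quad \Phi_k=\omega_k/\omega_{k-1},\quad L_k=(\Lambda/\Phi_k)[1/p].
$$
We normalize $\ord p=1$ and put $x_k=1/(p^{k-1}(p-1))$ for $k\in\Z$. For $k\geq1$ this is the valuation of the roots of $\Phi_k$. The {\it sign} of $k$ is $(-1)^k$.

\subsection{Overconvergent series}

Let $\cOE$ be the $p$-adic completion of $\Lambda[1/X]$ and let $\cE=\cOE[1/p]$. Let $\Ed\subset\cE$ be the subfield of series that converge on some annulus $0<\ord X\leq x$. For $0\neq f\in\Ed$, define $\mu(f)$ by $p^{-\mu(f)}f\in\cOE^\times$, and let $\lambda(f)$ be the $X$-adic order of this unit modulo $p$. For large $k$ the series $f$ has a value in $L_k$, whose normalized valuation is
\begin{equation}\label{eq:val}
\mu(f)(p^k-p^{k-1})+\lambda(f).
\end{equation}

For a finitely generated $\Lambda$-module $M$, put $M^\dagger=M\otimes_\Lambda\Ed$. A subspace of $M^\dagger$ has a specialization in $M\otimes L_k$ for all large $k$. By (\ref{eq:val}), specialization commutes for large $k$ with sums, intersections, images and preimages, and a subspace is determined by infinitely many of its specializations. We call a subspace {\it rational} if it is spanned by elements of $M$.

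For a closed interval $J\subset(0,\infty)$, let $A_J$ be the ring of analytic functions over $\Qp$ on $\ord X\in J$. All intervals will have rational endpoints. Given $x$, write $A_x=A_{[x,x]}$. Inside $A_x$ we have the ring $\Ain$ of functions on the disc $\ord X\geq x$ and the ring $\Aout$ of bounded functions on $0<\ord X\leq x$. Note that $\Aout\subset\Ed$ and $\Ain\cap\Aout=\Lambda[1/p]$.

\subsection{Hankel matrices}

For $f=\sum f_aX^a\in A_x$, let $f_-=\sum_{a<0}f_aX^a\in\Aout$. This defines a $\Lambda$-linear map from $A_x$ to
$$
{\mathcal D}=\cE/(\cOE+\Lambda[1/p])=X^{-1}(\Qp/\Zp)[X^{-1}].
$$
For a matrix $f$ over $A_x$, let $h(f)$ be the length of the $\Lambda$-module generated by the images of its columns in a power of $\mathcal D$. Put $h_f(r)=h(p^{-r}f)$. Clearly $h(f+f')\leq h(f)+h(f')$, and $h(WfW')\leq h(f)$ if $W$ and $W'$ have entries in $\Lambda$. We call $f$ {\it subquadratic} if $h_f(r)=o(r^2)$.

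\begin{lemma}\label{lem:hankel}~
\begin{enumerate}
\item We have $h_f(r)=\max(mr-\ord\Delta)$, where $\Delta$ runs over the minors of all sizes $m\geq0$ of the block matrix $(f_{-a-b-1})_{a,b\geq0}$. These minors satisfy $\ord\Delta\geq cm^2-Cm$ with $c>0$.
\item We have $h_f(r)=\sum_i\max(0,r-s_i)$ for a sequence of integers $s_i\geq ci-C$. The sequence is finite if and only if the entries of $f_-$ are rational functions.
\item Suppose that $f$ and $fW$ lie in $A_x$, where $W$ is meromorphic on $\ord X\geq x/4$. Then $h_{fW}(r)\leq h_f(2r)+O(r)$.
\item The subquadratic elements of $\Ed$ form a field $\Esq$ containing $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module in question is the $\Zp$-span, modulo $\Zp$, of the columns of $p^{-r}(f_{-a-b-1})$. Also $\ord f_{-a}\geq ax-O(1)$. So (1) and (2) follow from the theory of elementary divisors and from Kronecker's criterion for a Hankel matrix to have finite rank.

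For (3), suppose first that $W$ is holomorphic, so that $\ord W_a\geq-ax/4-O(1)$. Cut $W$ at degree $2r/x$. The tail has valuation at least $3r/2-O(1)$ on the circle, so it contributes nothing to $h_{fW}(r)$ for large $r$. The rest lies in $p^{-r}\Lambda$. Hence $h_{fW}(r)\leq h_f(2r)$ for large $r$. In general $W$ becomes holomorphic after multiplication by a distinguished polynomial. The kernel of that polynomial on ${\mathcal D}[p^{r+O(1)}]$ has length $O(r)$.

For (4), let $f,f'\in\cOE\cap\Ed$. Then $h_f(r)$ is the length of $(\Lambda+\Lambda f)/\Lambda$, computed inside $\cOE/p^r$. It follows that $h_{ff'}\leq h_f+h_{f'}$, and that $h_{1/f}(r)=h_f(r)+r\lambda(f)$ if $f\in\cOE^\times$.
\end{proof}

In particular $h_f(r)=O(r^2)$ and $h_f(r+1)-h_f(r)=O(r)$. If the sequence $(s_i)$ is infinite, then $h_f(r)/r\to\infty$.

\subsection{Galois cohomology}\label{sub:coh}

Let $\Sigma$ consist of the primes of $K$ above $p$, the infinite primes and the primes of bad reduction. The cohomology of $\Gal(K_\Sigma/K)$ with values in $T\otimes\Lambda$ is computed by a complex $P^0\to P^1\to P^2$ of finite free $\Lambda$-modules, with differential $\partial$. There are similar complexes $P_v$ for the finite primes $v\in\Sigma$, and maps $\loc_v:P\to P_v$. These complexes are compatible with change of coefficients to quotients of $\Lambda$, to $(\Lambda/\omega_n)\otimes\Qp/\Zp$ and to affinoid algebras. The same holds for $\Zp^2$-extensions (see \cite[\S4.2]{Ne} and \cite[\S1]{Pot}).

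By Shapiro's lemma, the cohomology of $V$ over $K_n$ is the sum over $k\leq n$ of the cohomology of $V\otimes L_k$ over $K$. We write $H^1_f(K_v,V\otimes L_k)$ for the $k$-th component of the Kummer image, and $H^1_f(K,V\otimes L_k)$ for the resulting Selmer group.

\section{Plus/minus subspaces over a $p$-adic field}\label{sec:local}

In this section $F$ is a finite extension of $\Qp$, and $\eta:G_F\to\Zp$ is any continuous homomorphism that is non-zero on inertia. Put $H=H^1(F,T\otimes\Lambda)$.

\begin{thm}\label{thm:local}
There is a unique decomposition $H^\dagger=H^+\oplus H^-$ such that $H^\pm$ specializes to $H^1_f(F,V\otimes L_k)$ for all large $k$ of sign $\pm$.
\end{thm}

Uniqueness is clear. It allows us to prove existence over a finite Galois extension of $F$ and then to take invariants. So we assume that $F$ contains the unramified quadratic field $\Qp(\sd)$, where $d\in\Zp^\times$, and that the extension $F_\infty/F$ cut out by $\eta$ is totally ramified. For $n\in\Z$, we say that an interval {\it lies in the $n$-th gap} if it is contained in $[p^{1/4}x_{n+1},p^{-1/4}x_n]$.

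\subsection{Vanishing of cohomology in the gaps}

\begin{lemma}\label{lem:tate}
Let $n$ be large and let $J$ lie in the $n$-th gap. Put $q=p^{n-1}$, and let $\tau\in\Gal(F_\infty/F)$, with $\eta(\tau)=q$, act on the first factor of $\widehat F_\infty\hot A_J$. Then the operator $f=1-\tau^{-1}+X^q$ is invertible. For each $x\in J$, its inverse lowers the valuation $v_x(\sum y_mX^m)=\min(\ord y_m+mx)$ by at most $1/2$.
\end{lemma}

\begin{proof}
Let $F_i$ be the fixed field of $\eta^{-1}(p^i\Zp)$ and let $\eta(\tau_i)=p^i$. By local class field theory, the upper ramification jumps of $F_\infty/F$ eventually increase by $e(F/\Qp)$ at each step. In the lower numbering this gives
$$
\ord(\tau_ny-y)\geq\ord y+x_{i-n}-O(p^{-i})\qquad(y\in F_i,\ i>n).
$$
The trace from $F_i$ to $F_{i-1}$ is congruent to $(\tau_{i-1}-1)^{p-1}$ modulo $p$. So the trace divided by $p$ lowers valuations by $O(p^{-i})$. Let $Y_i$ be its kernel. Then $\widehat F_\infty$ is the completed direct sum of $F_n$ and the $Y_i$ with $i>n$, and the projections lower valuations by $O(p^{-n})$.

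On $F_n$, the operator $\tau-1$ raises valuations by at least $x_1-O(p^{-n})$. On $Y_i$, the operator $\tau$ is a root of the $p$-power cyclotomic polynomial of degree $D=1/x_{i-n+1}$. So $(\tau-1)^{-1}$ is $p^{-1}(\tau-1)^{D-1}$ times a unit of $\Zp[\tau]$. It therefore lowers valuations by at most
$$
x_{i-n+1}+O(Dp^{-i})\leq x_2+O(p^{-n}).
$$
Since $p^{1/4}x_2\leq qx\leq p^{-1/4}x_1$, a geometric series inverts $f$ on each summand. The total loss is at most $qx+O(p^{-n})\leq x_1\leq1/2$.
\end{proof}

For a closed interval $I\subset(0,\infty)$, let $B_I$ be the completion of the ring $W({\mathcal O}_{\Cp^\flat})[1/p,1/[p^\flat]]$ for the valuations
$$
\sum p^i[y_i]\longmapsto\min(si+\ord y_i^\sharp)\qquad(s\in I).
$$
We use the following standard facts (see \cite[\S II.2]{FS}). Frobenius is an isomorphism $\vp:B_I\to B_{pI}$, and the sequence
\begin{equation}\label{eq:ff}
0\maps\Qp\maps B_{[s,ps]}\stackrel{\vp-1}{\maps}B_{[ps,ps]}\maps0
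\end{equation}
is exact. The group $G_{F_\infty}$ has no higher cohomology on $B_I$, and its invariants form the analogous ring $B_I(F_\infty^\flat)$ for the tilt of $\widehat F_\infty$. If $p^j\in I$, we have Fontaine's map $\theta\vp^{-j}:B_I\to\Cp$. These maps are the zeros of the period $t_{\rm dR}$ of $\Qp(1)$. With $D=D_{\rm cris}(V)$, the crystalline comparison gives
\begin{equation}\label{eq:cris}
t_{\rm dR}D\otimes B_I\subset V\otimes B_I\subset D\otimes B_I.
\end{equation}
Each of the two quotients is a sum of copies of $\Cp$, one for each power of $p$ in $I$.

\begin{lemma}\label{lem:acyclic}
There is an $x^*>0$, depending only on the ramification jumps of $\eta$, with the following properties for $J\subset(0,x^*]$.
\begin{enumerate}
\item If $J$ lies in a gap, then $\Cp\hot A_J$ has no $G_F$-cohomology.
\item If $IJ$ lies in a gap, then $V\otimes B_I\hot A_J$ has no $G_F$-cohomology.
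\item If in (2) we have $I=\{s\}$ with $s\notin p^{\Z}$, then a $1$-cocycle of norm at most $1$ is the coboundary of an element whose norm is bounded independently of $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\tau-1$ for the diagonal action is $\tau f$ plus a multiple of $p$. So (1) follows from Lemma \ref{lem:tate} and Tate's computation of the cohomology of $G_{F_\infty}$ on $\Cp$.

We next prove (2) and (3) with $\Qp$ in place of $V$. Using $\vp$, we may assume that $1\leq\min I<p$. Then $IJ$ lies in the $n$-th gap with $n$ large. The topology of $B_I(F_\infty^\flat)\hot A_J$ is defined by the valuations
$$
w\Big(\sum p^i[y_{im}]X^m\Big)=\min(si+\ord y_{im}^\sharp+sxm)\qquad(s\in I,\ x\in J).
$$
The maps $y\mapsto[y]$ and $y\mapsto y^\sharp$ are equivariant. Both are additive up to an error whose valuation exceeds the least valuation of a summand by at least $1$. So for $Z$ as displayed, computing $fZ$ up to terms of valuation $w(Z)+1$ amounts to computing $f(\sum_my_{im}^\sharp X^m)$ for each $i$, with respect to $v_{sx}$. Lemma \ref{lem:tate} gives $w(fZ)\leq w(Z)+1/2$.

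Conversely, let $Z=p^i[y]X^m$, and write $f^{-1}(y^\sharp)=\sum z_lX^l$ in $\widehat F_\infty\hot A_{IJ}$. Choose $y_l$ with $y_l^\sharp\equiv z_l\pmod{pz_l}$, and put $Z'=\sum p^i[y_l]X^{m+l}$. For all $s$ and $x$ at once,
$$
w(Z')\geq w(Z)-1/2\quad\text{and}\quad w(fZ'-Z)\geq w(Z)+1/2.
$$
By successive approximation $f$ is bijective, and its inverse loses at most $1/2$. As $w(p)\geq1$, the same holds for the diagonal $\tau-1$.

The cochain complex of $G_{F_\infty}$ on $B_I$ is strictly exact in positive degrees, by the open mapping theorem. It stays so, with the same bounds, after tensoring with $A_J$, which has the orthogonal basis $(X^m)$. Inflation and restriction now give (2) and (3) for $\Qp$.

The case of $V$ follows from the second inclusion in (\ref{eq:cris}) and from (1). Indeed, if $I$ contains a power of $p$, then $J$ itself lies in a gap.
\end{proof}

\subsection{The involution $\sigma$}

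\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $J\subset(0,x^*]$ be short, and choose $s$ so that $sJ$ lies in a gap, say the $n$-th. By (\ref{eq:ff}) and Lemma \ref{lem:acyclic},
\begin{equation}\label{eq:iso}
H\otimes_\Lambda A_J=H^1(F,V\otimes A_J)\cong H^1(F,V\otimes B_{[s,ps]}\hot A_J).
\end{equation}
Let $j$ be the endomorphism given on the right by multiplication by the element $(-1)^n\sd$ of $B_{[s,ps]}$. It does not change when $s$ is replaced by $ps$, since $\vp(\sd)=-\sd$. If $s<s'$ give the same $n$, then the cohomology for $[s,ps']$ restricts isomorphically to that for $[s,ps]$ and to that for $[s',ps']$. This follows from the Mayer--Vietoris sequence and Lemma \ref{lem:acyclic}. So $j$ is independent of $s$, and the operators for the various $J$ glue.

We check that $j$ is bounded. Cover $(0,x^*]$ by overlapping intervals $p^{-i}J$, with $J$ in a finite set. Then finitely many $s\notin p^{\Z}$ suffice. Let $z$ be a cocycle with values in $T\otimes\Lambda$. By Lemma \ref{lem:acyclic}(3), $(\vp-1)(\sd\,z)$ is the coboundary of a uniformly bounded element. Lift this element boundedly through (\ref{eq:ff}), and subtract the coboundary of the lift from $\sd\,z$. We obtain a uniformly bounded cocycle with values in $V\otimes A_J$ that represents $\pm jz$. Now fix a basis of $H\otimes{\rm Frac}\,\Lambda$. The coordinates of a class are linear forms over ${\rm Frac}\,\Lambda$ in the values of a cocycle on finitely many topological generators of $G_F$. So the matrix of $j$ is bounded near $\ord X=0$, and $j$ acts on $H^\dagger$.

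Since $a_p=0$, the formal group of $E$ is a Lubin--Tate group over $\Zp[\sd]$. So $V$ has a $G_F$-endomorphism $\vartheta$ with $\vartheta^2=d$. Choose its sign so that it acts by $-\sd$ on the summand $\Cp$ of $V\otimes\Cp=\Cp(1)\oplus\Cp$. Then
$$
\sigma=d^{-1}j\vartheta
$$
is an involution of $H^\dagger$. Let $H^\pm$ be its $(\pm1)$-eigenspace.

Suppose that $x_k\in J$. Then $p^{k-n}\in[s,ps]$, and $\theta\vp^{n-k}$ sends $(-1)^n\sd$ to $(-1)^k\sd$. Consider the map
$$
H^1(F,V\otimes L_k)\maps H^1(F,V\otimes\Cp\otimes L_k)=H^1(F,\Cp\otimes L_k).
$$
It turns $\sigma$ into $(-1)^{k+1}$, so it kills the $(-1)^k$-eigenspace. This map is the dual exponential. Its kernel is $H^1_f$, which has half the total dimension (see \cite[\S3]{BK}). Thus each of $H^+$ and $H^-$ has at most half the dimension of $H^\dagger$. Both therefore have exactly half, and the theorem follows.
\end{proof}

\begin{remark}\label{rem:IP}
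Let $F=\Qp$ and let $\eta$ be surjective on inertia. By \cite[\S4.3, Proposition 4.16]{IP}, the free rank two module $H$ has direct summands ${\bf H}^1_\pm(T)$ of rank one that are orthogonal to the plus/minus local points at every layer. They therefore specialize to $H^1_f(\Qp,V\otimes L_k)$ for $k=0$ and for all $k$ of sign $\pm$. Hence $H^\pm={\bf H}^1_\pm(T)^\dagger$ is rational in this case.
\end{remark}

\section{Indices of some $\Lambda$-modules}\label{sec:index}

\begin{defn}
A {\it system} is a finite free $\Lambda$-module $M$ together with subspaces $U_k\subset M\otimes L_k$ for $k\geq0$. We require that there be subspaces $U^\pm\subset M^\dagger$ which specialize to $U_k$ for all large $k$ of sign $\pm$. We put
$$
M[k]=\{y\in M: y\bmod\Phi_k\in U_k\},\qquad M(n)=\bigcap_{k\leq n}M[k],
$$
and we let $i_n(M)$ be the length of the cokernel of $M/M(n)\to\bigoplus_{k\leq n}M/M[k]$.
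\end{defn}

\begin{thm}\label{thm:index}
Let $M$ be a system, and let $\pm$ denote the sign of $n$.
\begin{enumerate}
\item If $U^+\cap U^-$ and $U^++U^-$ are both rational, then there are $\alpha^\pm,\beta^\pm\in\Q$ with $i_n(M)-i_{n-1}(M)=\alpha^\pm p^n+\beta^\pm$ for large $n$.
\item If exactly one of them is rational, then there are $\alpha^\pm\in\Q$ and matrices $f^\pm$ over some $A_x$ such that
$$
i_n(M)=\alpha^\pm p^n-h_{f^\pm}(\lfloor n/2\rfloor)+O(n)\quad\text{and}\quad h_{f^\pm}(r)/r\to\infty.
$$
If $f^+$ or $f^-$ is subquadratic, then both subspaces are defined over $\Esq$.
\end{enumerate}
\end{thm}

The proof occupies the rest of the section. Note first that
\begin{equation}\label{eq:step}
i_n(M)-i_{n-1}(M)=\length M/(M(n-1)+M[n]).
\end{equation}
This module is killed by $p$, because $p\in(\omega_{n-1},\Phi_n)$. So the cokernel defining $i_n(M)$ is killed by $p^n$. From now on $n$ runs through the large integers of one fixed sign, and $r=\lfloor n/2\rfloor$. In identities between matrices, $O(p^n)$ means $p^n$ times a bounded matrix.

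\subsection{Bases in the rational case}

Assume that both subspaces are rational. Choose orthogonal idempotents $e_0,e_+,e_-,e_1$ on $M^\dagger$, with sum $1$, such that $U^\pm$ is the image of $e_0+e_\pm$. Choose $n_0$ and $x_{n_0+1}<x<x_{n_0}$ so that their entries lie in $\Aout$ and so that they describe $U_k$ for all $k>n_0$. Let $a_n^\pm$ be the product of the $\Phi_k$ with $n_0<k\leq n$ and $k$ of sign $\pm$. Put
$$
Q_n=e_0+a_n^-e_++a_n^+e_-+a_n^+a_n^-e_1,\qquad Q_n'=e+\Phi_n(1-e),
$$
where $e=e_0+e_\pm$ for the sign of $n$. On every closed subdisc of the open unit disc we have $\Phi_k=p(1+O(p^k))$. Hence
$$
p^{-r}a_n^\pm=\ell^\pm+O(p^n),
$$
where $\ell^\pm$ is holomorphic on the open unit disc and is a unit of $\Ain$. These are essentially Pollack's half-logarithms \cite{Po}. The bases below play the part of Sprung's matrices \cite{Sp}.

\begin{lemma}\label{lem:bases}
There are invertible matrices $B_n=B+O(p^n)$ and $B_n'=B'+O(p^n)$ over $\Aout$, with $B$ and $B'$ invertible, such that the columns of $Q_nB_n$ and of $Q_n'B_n'$ are $\Lambda[1/p]$-bases of $M(n)[1/p]$ and of $M[n][1/p]$.
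\end{lemma}

\begin{proof}
Suppose that $\Theta_n=\Theta+O(p^n)$ with $\Theta$ invertible over $A_x$. Gluing two discs by $\Theta$ gives a vector bundle on ${\bf P}^1$, and this bundle is a sum of line bundles. So we have a Birkhoff factorization $\Theta=YB^{-1}$, with $Y$ invertible over $\Ain$ and $B$ invertible over $\Aout$. By successive approximation,
$$
Y^{-1}\Theta_nB=(1+R_+)(1+R_-),
$$
where $R_\pm=O(p^n)$, the matrix $R_+$ has entries in $\Ain$, and $R_-$ involves only negative powers of $X$. Thus $\Theta_n=Y_nB_n^{-1}$, with $Y_n$ invertible over $\Ain$ and $B_n=B+O(p^n)$ invertible over $\Aout$.

Since $\Lambda[1/p]$ is principal, $M(n_0)[1/p]$ has a basis adapted to the rational flag $U^+\cap U^-\subset U^++U^-\subset M^\dagger$. Let $Z$ be its matrix, which is invertible over $A_x$. Let $\Delta_n$ be the block diagonal matrix $(1,p^r,p^{2r})$ for this flag. With $m$ the rank of $M$, we have
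$$
M(n)[1/p]=Z\Delta_n(\Ain)^m\cap Q_n(\Aout)^m.
$$
Only the first block row of $Z^{-1}e_0$ is non-zero, and the third block row of $Z^{-1}e_\pm$ vanishes. So $\Theta_n=\Delta_n^{-1}Z^{-1}Q_n$ has the form $\Theta+O(p^n)$. The determinant of $\Theta$ is $\det Z^{-1}$ times powers of $\ell^\pm$, hence a unit. Factoring $\Theta_n$ gives $Q_nB_n=Z\Delta_nY_n$, which is the desired basis.

For $M[n]$, argue in the same way with $\Theta_n=Q_n'=e+p(1-e)+O(p^n)$.
\end{proof}

\subsection{The exact formula}

Let $\vp$ be the endomorphism of $\cOE$ with $\vp(X)=(1+X)^p-1$.

\begin{lemma}\label{lem:Pi}
For each $c\geq1$ there is a finite flat extension $\Lambda'=(\Z/p^c)[[z]]$ of $\Lambda/p^c$ with the following properties. The map $\vp$ extends to $\Lambda'$ by $\vp(z)=z^p$, we have $X\in z\Lambda'$, and there is a $\Pi\in z\Lambda'$ with $\Pi\vp(\Pi)=X$.
\end{lemma}

\begin{proof}
Embed $\cOE/p^c$ in the truncated Witt vectors of the perfection of $\Fp((X))$ by $1+X\mapsto[1+X]$. Modulo $p$ the equation is $\Pi^{p+1}=X$. Each further digit of $\Pi$ requires a root of an equation $u^p+u=b$ over a local field with residue field $\Fp$. The Galois group acts on the roots by affine maps with linear part $\pm1$. So the equation either has a root or is irreducible. In the second case a root generates a totally ramified extension. (An unramified one would be Galois of odd degree $p$, and would contain the differences of the roots, which generate ${\bf F}_{p^2}$.)

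Thus $\Pi$ exists over the perfection of a finite extension $\Fp((\bar z))$. The truncated Witt ring of that perfection is the union of the rings $(\Z/p^c)((z))$ with $z=[\bar z]^{1/p^i}$. Take $i$ large. Then $X\in z\Lambda'$, and $\Lambda'$ is finite flat over $\Lambda/p^c$ because this is so modulo $p$. Finally,
\begin{equation}\label{eq:Pi}
\Phi_k=\vp^{k+1}(\Pi)/\vp^{k-1}(\Pi)\qquad(k\geq1).
\end{equation}
So $\vp^{2k}(\Pi)=\Pi\,\Phi_1\Phi_3\cdots\Phi_{2k-1}$ tends to $0$, which forces $\Pi\in z\Lambda'$.
\end{proof}

\begin{lemma}\label{lem:length}
Let $R=\Lambda'[[z']]$ and $f_q=z'-z^q$, and let $u$ be a map of finitely generated $R$-modules. Suppose that the image of $u$ modulo $f_q$ is finite for all $q$ in an infinite set. Then its length is $\alpha q+\beta$ for all large $q$ in that set, with $\alpha,\beta\in\Z$.
\end{lemma}

\begin{proof}
A non-maximal prime of $R$ contains at most one $f_q$. So for a finitely generated module $N$ and large $q$, the kernel $N[f_q]$ equals the kernel of $z'$ on the maximal finite submodule of $N$. Let $N$ be the target of $u$ and $Z$ its image. The exact sequence
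$$
N[f_q]\maps(N/Z)[f_q]\maps Z/f_q\maps N/f_q
$$
shows that the length we want differs by a constant from $\length Z/f_q-\length Z[f_q]$.

Here $\dim Z\leq1$. By additivity we may take $Z=R/{\mathfrak q}$ of dimension one. The last expression is then a fixed multiple of the order of $z'-z^q$ in the normalization of $R/\mathfrak q$. That order is proportional to $q$ if $z'\in\mathfrak q$, and is eventually constant otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}(1)]
Apply Lemma \ref{lem:bases} to $n-1$ and to $n$, and put $C=Q_{n-1}B_{n-1}$ and $C'=Q'_nB_n'$. Scale $B_{n-1}$ and $B_n'$ by a fixed power of $p$ so that their products with the four idempotents have entries in $\cOE$. Then $C$ and $C'$ have entries in $\Lambda$. The $\Phi_k$ are units of $\cOE$, so there is a fixed $c$ such that $p^cC^{-1}$ and $p^cC'^{-1}$ have entries in $\cOE$. Therefore
$$
M(n-1)=\{p^{-c}Cy: y\in M,\ Cy\in p^cM\},
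$$
and likewise for $M[n]$. The module in (\ref{eq:step}), being killed by $p$, is then isomorphic to the image of
\begin{equation}\label{eq:u}
M\maps\frac{M/p^c\oplus M/p^{c+1}}{\{(Cy,\,Cy+C'y'):y,y'\in M\}},\qquad y''\longmapsto(0,p^cy'').
\end{equation}

Modulo $p^{c+1}$ and for large $n$, the entries of $C$ and $C'$ are fixed $\cOE$-linear combinations of
$$
1,\quad a_{n-1}^+,\quad a_{n-1}^-,\quad a_{n-1}^+a_{n-1}^-,\quad\Phi_n-p.
$$
Extend scalars to the ring $\Lambda'$ of Lemma \ref{lem:Pi} for $c+1$. This multiplies lengths by a constant. We have $\Phi_n-p=\vp^{n-1}(\Phi_1-p)$, and the products $a_{n-1}^\pm$ telescope by (\ref{eq:Pi}). So each of the last four elements has the form $b\cdot b'(z^{p^{n-1}})$, with fixed $b\in\Lambda'[1/z]$ and $b'\in z\Lambda'$. In particular the coefficients of $1$ have no pole.

If $N$ bounds the orders of all the poles that occur, then (\ref{eq:u}) is obtained from a fixed map of $R$-modules by setting $z'=z^{p^{n-1}-N}$. Lemma \ref{lem:length} completes the proof.
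\end{proof}

\subsection{The irrational case}

\begin{proof}[Proof of Theorem \ref{thm:index}(2)]
Two operations change $i_n(M)$ by only $O(n)$. The first is altering finitely many $U_k$. Indeed, the cokernel is killed by $p^n$, and each $M/M[k]$ has finite rank over $\Zp$. The second is replacing $M$ by a free submodule $M'$ such that $M/M'$ is finitely generated over $\Zp$. Indeed, $M/(M'+M[k])$ then has bounded length. So $M/(M'+M(n))$ is killed by $p^{n+O(1)}$, and it has boundedly many generators over $\Zp$.

Choose a basis of $M\otimes\Lambda_{(p)}$ adapted to the rational subspace. By the second operation we may assume that it is a basis of $M$. Write the other subspace as a graph, using a Pl\"ucker coordinate of least $\mu$-invariant. We obtain a decomposition $M=M_0\oplus M_1\oplus M_2$ and a matrix $g:M_j^\dagger\to M_{j+1}^\dagger$ over $\cOE\cap\Ed$, with $j=0$ or $j=1$, such that
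$$
(1-g)(U^+\cap U^-)=M_0^\dagger,\qquad(1-g)(U^++U^-)=M_0^\dagger\oplus M_1^\dagger.
$$
The subspaces $(1-g)U^\pm$ define a second system $\widetilde M$. It is the direct sum of three systems $M_0$, $M_1$, $M_2$, and part (1) applies to it. Choose $n_0$ and $x$ as before for $\widetilde M$, and so that $g$ has entries in $\Aout$. By the first operation, we may assume that neither system imposes a condition for $k\leq n_0$.

Let $\rho$ be the map from $M\otimes\Aout$ to the sum over $n_0<k\leq n$ of the quotients defining $\widetilde M$. The corresponding map for $M$ is $\rho\circ(1-g)$. By (\ref{eq:val}), the values of $g$ in $L_k$ have normalized valuations bounded below. So at each single $k$ the two image lattices have bounded relative index. It follows that
$$
i_n(M)=i_n(\widetilde M)-d_n+O(n),
$$
where $p^{d_n}$ is the generalized index $[\rho((1-g)M):\rho(M)]$. These two lattices have the same projection to the blocks other than $j+1$. Intersecting them with block $j+1$ gives
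$$
d_n=\length M_j(n)/\{y\in M_j(n):\rho(gy)\in\rho(M_{j+1})\}.
$$

Each $M_i/M_i(n)$ is free over $\Zp$, so $M_i(n)$ is free over $\Lambda$. Let $C_i$ be the matrix of a basis. It is invertible over $\cOE$ and over $\Ain$, and its columns generate the kernel of $\rho$ on $M_i\otimes\Aout$. Write $C=C_{j+1}$. We claim that for a vector $y$ over $\Aout\cap\cOE$,
$$
\rho(y)\in\rho(M_{j+1})\iff(C^{-1}y)_-\text{ has coefficients in }\Zp,
$$
where the principal part is taken in $A_x$. Suppose that $y=y_0+Cw$ with $y_0\in M_{j+1}$ and $w$ over $\Aout$. Then $w$ has entries in $\cOE$, and $(C^{-1}y)_-=w_-$. Conversely, suppose that $w=(C^{-1}y)_-$ is integral. Then $y-Cw$ has entries in $\Ain\cap\Aout\cap\cOE=\Lambda$. This proves the claim, and so
$$
d_n=h(C_{j+1}^{-1}gC_j).
$$

We may take $C_0=1$ and $C_2=a_n^+a_n^-$. By Lemma \ref{lem:bases},
$$
C_1=p^r(Y+O(p^n))W_n,\qquad Y=(\ell^-e_++\ell^+e_-)B.
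$$
Here $Y$ is invertible over $\Ain$, and $p^cW_n^{\pm1}$ has entries in $\Lambda$ for a fixed $c$. Put $f=Y^{-1}g$ if $j=0$, and $f=(\ell^+\ell^-)^{-1}gY$ if $j=1$. Terms of size $O(p^{n-r})$ have integral principal part, so $h_f(r-c)\leq d_n\leq h_f(r+c)$. Thus $d_n=h_f(r)+O(n)$, which gives the formula.

The matrices $Y$ and $\ell^+\ell^-Y^{-1}=B^{-1}(\ell^+e_++\ell^-e_-)$ are holomorphic on both sides of the circle, and hence on the open unit disc. Since $g$ is the product of $f$ with one of them, Lemma \ref{lem:hankel}(3) gives $h_g(r)=O(h_f(2r)+r)$. Now $g$ is not defined over ${\rm Frac}\,\Lambda$, so $g_-$ is not rational. Therefore $h_f(r)/r\to\infty$. Finally, if $f$ is subquadratic then so is $g$.
\end{proof}

\section{Growth of Tate--Shafarevich groups}\label{sec:growth}

We return to the global situation. For a finite prime $v\in\Sigma$, put $H_v=H^1(K_v,T\otimes\Lambda)$. There are subspaces $H_v^\pm\subset H_v^\dagger$ that specialize to $H^1_f(K_v,V\otimes L_k)$ for large $k$ of sign $\pm$. If $v\nmid p$, then $H_v^\dagger=0$. If $v$ ramifies in $\Kinf$, we use Theorem \ref{thm:local}. If $v\mid p$ is unramified in $\Kinf$, then the norm maps on the formal group are surjective, and we let $H_v^+=H_v^-$ be the span of the norm-compatible points. In every case $H_v^+\cap H_v^-$ and $H_v^++H_v^-$ are rational.

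\begin{defn}
Let $S^\pm$ be the space of classes in $H^1(K_\Sigma/K,T\otimes\Lambda)^\dagger$ whose localization at each finite $v\in\Sigma$ lies in $H_v^\pm$. Let $r^\pm=\dim S^\pm$.
\end{defn}

The space $S^\pm$ specializes to $H^1_f(K,V\otimes L_k)$ for large $k$ of sign $\pm$. So for large $n$ of sign $\pm$,
\begin{equation}\label{eq:corank}
\cork\Sel(E[p^\infty]/K_n)-\cork\Sel(E[p^\infty]/K_{n-1})=r^\pm(p^n-p^{n-1}).
\end{equation}

\begin{thm}\label{thm:growth}
Let $p$ be an odd prime of good reduction for $E/\Q$ with $a_p=0$, and let $\Kinf/K$ be any $\Zp$-extension of any number field. Let $\pm$ denote the sign of $n$.
\begin{enumerate}
\item If $S^++S^-$ is rational, then there are $\mu^\pm,\lambda,\nu^\pm\in\Q$ such that
$$
e_n=\mu^\pm p^n+\lambda n+\nu^\pm\quad\text{for all large }n.
$$
\item If $S^++S^-$ is not rational, then there are $\mu^\pm\in\Q$ and infinite sequences of integers $s_i^\pm\geq ci-C$, with $c>0$, such that
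$$
e_n=\mu^\pm p^n-\delta^\pm(n)+O(n),\qquad\delta^\pm(n)=\sum_{i\geq1}\max\Big(0,\frac n2-s_i^\pm\Big).
$$
In particular $\delta^\pm(n)=O(n^2)$ and $\delta^\pm(n)/n\to\infty$.
\item If $S^++S^-$ is not defined over $\Esq$, then $\limsup\delta^\pm(n)/n^2>0$ for both signs.
\end{enumerate}
\end{thm}

We will express $e_n$ through three systems. Let
$$
N=P^2\oplus\bigoplus_vP_v^1,\qquad u=(\partial,(\loc_v)_v):P^1\maps N.
$$
Let $U_k\subset N\otimes L_k$ be the sum over $v$ of the spaces of cocycles in $P_v^1\otimes L_k$ whose class lies in $H^1_f$. This makes $N$ a system for which $U^+\cap U^-$ and $U^++U^-$ are rational. Let $N'$ be the module $P^1$ with the subspaces $u^{-1}(U_k)$. Let $N''$ be the module $N$ with the subspaces $U_k+u(P^1\otimes L_k)$. Finally, let $t_k$ be the length of the $\Zp$-torsion of $N/(N[k]+uP^1)$.

\begin{lemma}\label{lem:euler}
We have
$$
e_n=\sum_{k\leq n}t_k+i_n(N')-i_n(N)+i_n(N'').
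$$
For large $k$ of a given sign, $t_k$ has the form $\mu(p^k-p^{k-1})+\lambda$.
\end{lemma}

\begin{proof}
The subgroup $(N(n)/\omega_nN)\otimes\Qp/\Zp$ of $(N/\omega_nN)\otimes\Qp/\Zp$ is the image of $\bigoplus_{k\leq n}U_k$. It contains all local coboundaries. So it consists exactly of the local cocycles whose classes come from local points tensored with $\Qp/\Zp$. Hence $\Sel(E[p^\infty]/K_n)$ is the kernel of
$$
(P^1/\omega_n)\otimes\Qp/\Zp\maps(N/N(n))\otimes\Qp/\Zp
$$
modulo the divisible group of global coboundaries. It follows that $e_n$ is the length of the $\Zp$-torsion of $N/(N(n)+uP^1)$. This torsion is the only homology of the complex
$$
0\maps N'/N'(n)\maps N/N(n)\maps N''/N''(n)\maps0.
$$
The same complex with $[k]$ in place of $(n)$ has homology of length $t_k$. Embed the first complex in the sum of the others, and take Euler characteristics. This gives the formula.

The elements $f\in\Ed$ with $(\mu(f),\lambda(f))\geq(0,0)$ in the lexicographic order, together with $0$, form a valuation ring $\mathcal V$. Each element of $\mathcal V$ has integral values in $L_k$ for large $k$. The image of $N\otimes\mathcal V$ in $N^\dagger/U^\pm$ is free over $\mathcal V$, so it specializes to $N/N[k]$ for large $k$ of sign $\pm$. The map to it from $P^1\otimes\mathcal V$ can be put in diagonal form. Then $t_k$ is the sum of the valuations in $L_k$ of the non-zero diagonal entries, and (\ref{eq:val}) applies.
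\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
For $N'$, the intersection of the two subspaces is rational, and their sum is rational if and only if $S^++S^-$ is. For $N''$ the sum is rational. So Theorem \ref{thm:index} applies to all three systems. Together with Lemmas \ref{lem:euler} and \ref{lem:hankel}, it gives (2) and (3). The point is that the Hankel terms of $N'$ and $N''$ enter with the same sign, while $N$ has none.

For (1), we must also show that the intersection for $N''$ is rational. Put $H=\bigoplus H_v^\dagger$ and $H^\pm=\bigoplus H_v^\pm$, and let $G\subset H$ be the image of global cohomology. The intersection for $N''$ is rational if $(G+H^+)\cap(G+H^-)$ is.

The local Tate pairings give a perfect pairing on $H$. It is defined over $\Lambda$ and is sesquilinear for $1+X\mapsto(1+X)^{-1}$. Each of $H^+$, $H^-$ and $G$ is its own orthogonal complement, as one sees by specializing and using local and global duality. So the orthogonal complement of $(G+H^+)\cap(G+H^-)$ is
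$$
(G\cap H^+)+(G\cap H^-)=\loc(S^++S^-),
$$
which is rational. Thus $e_n-e_{n-1}=\alpha^\pm p^n+\beta^\pm$ for large $n$, and (1) follows by summation.
\end{proof}

\begin{cor}\label{cor:exact}
Formula (\ref{eq:iw}) holds in each of the following cases.
\begin{enumerate}
\item Every prime $v$ that ramifies in $\Kinf$ is totally ramified and has $K_v=\Qp$.
\item The coranks of $\Sel(E[p^\infty]/K_n)$ are bounded.
\end{enumerate}
\end{cor}

\begin{proof}
In the first case $S^+$ and $S^-$ are rational by Remark \ref{rem:IP}. In the second they vanish by (\ref{eq:corank}).
\end{proof}

\section{Towers in which Iwasawa's formula fails}\label{sec:example}

\subsection{Statement of results}

We now impose the following hypothesis.
\begin{itemize}
\item {\bf Hypothesis Q} (for quartic):
\begin{enumerate}
\item $K=K'K''$, where $K'$ and $K''$ are imaginary quadratic fields.
\item The prime $p$ splits in $K'$, is inert in $K''$, and does not divide the class number of $K'$.
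\item $E(K')$ is finite, $E(K)$ has rank one, and $\Sha(E/K)[p^\infty]$ is finite.
\end{enumerate}
\end{itemize}
Let $\eta',\eta'':G_K\to\Zp$ be surjections coming from the anticyclotomic $\Zp$-extensions of $K'$ and $K''$. For $t\in p\Zp$, put $\eta_t=\eta'+t\eta''$.

\begin{thm}\label{thm:example}
Assume (Q). There is an $N$ such that, for all but countably many $t\in p^N\Zp$, the $\Zp$-extension cut out by $\eta_t$ falls under case (2) of Theorem \ref{thm:growth}. For almost all $t\in p^N\Zp$, in the sense of Haar measure, it also satisfies $\limsup\delta^\pm(n)/n^2>0$.
\end{thm}

\begin{cor}\label{cor:14}
Let $E=X_0(14)$ and $p=5$. There are uncountably many $\Z_5$-extensions of $\Q(\zeta_{12})$ for which
$$
\frac{\mu^\pm5^n-e_n}{n}\maps\infty\qquad\text{and}\qquad0<\limsup_{n\to\infty}\frac{\mu^\pm5^n-e_n}{n^2}<\infty.
$$
\end{cor}

\begin{proof}
We have $a_5=0$. Take $K'=\Q(i)$ and $K''=\Q(\sqrt{-3})$. The twists of $E$ by $1$, $-1$, $-3$, $3$ have conductors $14$, $112$, $126$, $1008$ and analytic ranks $0$, $0$, $0$, $1$ (see \cite{Cr}). So (Q) holds by the theorems of Gross--Zagier and Kolyvagin.
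\end{proof}

\subsection{The derivative of $\sigma$}

Let $w$ be one of the two primes of $K$ above $p$, and let $F=K_w=\Qp(\sd)$. On $G_F$, the homomorphism $\eta'$ is the restriction of a totally ramified homomorphism of $G_{\Qp}$. The homomorphism $\eta''$ spans the line in $H^1(F,\Qp)$ on which $\Gal(F/\Qp)$ acts by $-1$.

Let $G_K$ act on $\Lambda_2=\Zp[[X,X']]$ by $(1+X)^{\eta'}(1+X')^{\eta''}$. Since $E(F)[p]=0$, the $G_F$-cohomology of $T\otimes\Lambda_2$ is concentrated in degree one, where it is free of rank four. Modulo $X'$ it is the sum $H_1\oplus H_\varepsilon$ of the invariants and the anti-invariants of $\Gal(F/\Qp)$. Fix a basis adapted to this sum modulo $X'$. Putting $1+X'=(1+X)^t$ gives a basis of $H_w$ for each $\eta_t$. Let $\sigma(t)$ be the matrix of the involution $\sigma$ in this basis.

\begin{prop}\label{prop:derivative}
Let $x$ be small and lie in a gap.
\begin{enumerate}
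\item For $t\in p\Zp$, the matrix $\sigma(t)$ has entries in $\Aout$. For large $N$ there is a matrix $\sigma_0+\sigma_1t+\cdots$ over ${\mathcal A}=A_x\langle t/p^N\rangle$ that specializes to $\sigma(t)$ for all $t\in p^N\Zp$.
\item We have $\sigma_1=g\Omega+\Omega'$, where $g\in A_x$ is not subquadratic. Here $\Omega$ and $\Omega'$ are meromorphic on $\ord X\geq x/4$, with coefficients in $\Qp(\sqrt{-p})$, and $\Omega$ is invertible and interchanges $H_1$ and $H_\varepsilon$.
\end{enumerate}
\end{prop}

The proof uses cyclotomic $(\vp,\Gamma)$-modules. It compares the images of $1-\alpha\vp$ and $1+\alpha\vp$; comparisons of this kind were made for another purpose in \cite{CDP}.

Let $\pi=[(1,\zeta_p,\zeta_{p^2},\dots)]-1$. For $\min I$ large, let $R^I\subset B_I$ be the ring of Laurent series in $\pi$ over $F$ that converge for $\ord\pi\in x_0/I$. Let $R^+$ be the ring of functions on the open unit disc, and let $\psi$ be the usual left inverse of $\vp$. Choose a generator $\gamma$ of $\Gamma=\Gal(F(\mu_{p^\infty})/F)$ such that $\eta'$ takes the value $1$ on its lifts to inertia. Let $a\in\Zp^\times$ be its cyclotomic character. We recall the following facts (see \cite{CC}, \cite{Co} and \cite[\S3.1]{KPX}).
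\begin{enumerate}
\item[(a)] The Colmez transform $\widehat f(z)=\res\big((1+\pi)^zf\,\frac{d\pi}{1+\pi}\big)$ is a continuous function of $z\in\Zp$. It vanishes exactly when $f\in R^+$, and every power series converging on the closed unit disc is a transform. The transforms of $(1+\pi)f$, $\psi f$, $\vp f$ and $\gamma f$ are
$$
\widehat f(z+1),\qquad\widehat f(pz),\qquad1_{p\Zp}(z)\widehat f(z/p),\qquad a^{-1}\widehat f(z/a).
$$
\item[(b)] The modules $\Zp[[\pi]]^{\psi=0}$, $(R^+)^{\psi=0}$ and $(R^I)^{\psi=0}$ are free on $1+\pi$. The respective rings are $\Zp[[\Gamma]]$, the functions on the space of characters of $\Gamma$, and the functions on its subset $\ord(\gamma^{p-1}-1)\in x_{-1}/I$.
\item[(c)] The ring $R^I$ is a $\Gamma$-equivariant direct summand of the invariants of $G_{F(\mu_{p^\infty})}$ on $B_I$.
\end{enumerate}
We also need an estimate. For the Gauss valuation with $\ord\pi=x_0/s$, the operator $\gamma^{p-1}-1$ raises valuations on $R^I$ by at least $(p-1)\ord\pi=p/s$. Write $a^{p-1}=1+pa'$. For $p\nmid i$, this operator sends $(1+\pi)^i\vp(f)$ to $(1+\pi)^i\vp\big((1+\pi)^{ia'}\gamma^{p-1}f-f\big)$. Hence
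\begin{enumerate}
\item[(d)] on $(R^I)^{\psi=0}$, the operator $\gamma^{p-1}-1$ is invertible and raises the valuation at $s$ by exactly $x_{-1}/s$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:derivative}]
Each $\eta_t$ maps $1+p^i{\mathcal O}_F$ onto $p^{i-1}\Zp$. So the constant $x^*$ of Lemma \ref{lem:acyclic} is independent of $t$. As $H_w$ is free, this gives the first assertion of (1).

Exactness of a complex of Banach spaces in a bounded range of degrees is stable under small perturbations of the differentials. So for large $N$, the vanishing used in (\ref{eq:iso}) persists when $A_x$ is replaced by $\mathcal A$, with the action $(1+X)^{\eta'+t\eta''}$. Thus $j$ and $\sigma$ are defined over $\mathcal A$, compatibly with specialization. This proves (1).

For (2) we work modulo $t^2$ and extend coefficients to $\Qp(\sqrt{-p})$. Let $\mathcal B$ be the ring of functions on $\ord X\geq x/4$, with $t$ adjoined subject to $t^2=0$.

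\medskip\noindent
{\it Step 1: a model for the deformation.} Let $c=p^{-1}\log(\pi^p/\vp(\pi))$. Applying $(1+\pi)\frac{d}{d\pi}$ to $c$ gives $(1-\vp)\frac{1+\pi}{\pi}$. So $\widehat c(z)=-1/z$ on $\Zp^\times$, and $\widehat c=0$ on $p\Zp$. Since $(\gamma-1)c\in\Zp[[\pi]]$, there is a $b\in\Zp[[\pi]]$ with $(1+\vp)b=-(\gamma-1)c$.

With $\epsilon^2=0$, the multipliers $1+\epsilon\sd\,c$ for $\vp$ and $1+\epsilon\sd\,b$ for $\gamma$ define an overconvergent \'etale $(\vp,\Gamma)$-module of rank one. It corresponds to a character $1+\epsilon\eta^*$ of $G_F$, with $\eta^*$ anti-invariant. If $\eta^*$ were zero, we would have $c=(1+\vp)f$ for some $f$. Then $\widehat f(p^i)=(-1)^{i+1}$, which contradicts continuity at $0$. So $\eta''$ is a multiple of $\eta^*$, and
$$
(1+X)^{t\eta''}=1+\epsilon\eta^*,\qquad\epsilon=(\text{a non-zero constant})\cdot t\log(1+X).
$$

On $t_{\rm dR}D$ the Galois group acts by the cyclotomic character, and $\vp$ has eigenvalues $\pm\sqrt{-p}$. The unramified part of $(1+X)^{\eta'}$ has a period in $W(\overline{\bf F}_p)[[X]]^\times$, on which $\vp$ acts by some $\beta\in1+X\Lambda$. Multiply an eigenvector of $\vp$ by this period and by a period of $1+\epsilon\eta^*$. For $\alpha=\pm\sqrt{-p}\,\beta$ we obtain an element $e_\alpha\in V\otimes B_I\hot\mathcal B$, fixed by $G_{F(\mu_{p^\infty})}$, with
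$$
\vp e_\alpha=\alpha(1+\epsilon\sd\,c)e_\alpha,\qquad\gamma e_\alpha=a(1+X)(1+\epsilon\sd\,b)e_\alpha.
$$
Put $D_\alpha^I=(R^I\hot{\mathcal B})e_\alpha$.

\medskip\noindent
{\it Step 2: classes that are holomorphic on the disc.} Let $u_\alpha=\sum_{i\geq0}\alpha^i(1+\pi)^{p^i}$, so that $(1-\alpha\vp)u_\alpha=1+\pi$. We want to solve
$$
(\psi+\alpha)u_\alpha'=\psi(cu_\alpha).
$$
The transform of $cu_\alpha$ is $\sum\alpha^i\widehat c(z+p^i)$, so that of $\psi(cu_\alpha)$ is $-1/(1+pz)$. By (a), we solve the equation modulo $R^+\hot\mathcal B$ by taking
$$
\widehat{u'_\alpha}(z)=-\sum_{k\geq0}\frac{(-p)^kz^k}{p^k+\alpha}.
$$
On $R^+\hot\mathcal B$ the operator $\psi+\alpha$ has the right inverse $\sum_{i\geq0}(-\alpha)^i\vp^{i+1}$. So there is an exact solution with this transform. Put
$$
\xi_\alpha=(u_\alpha+\epsilon\sd\,u'_\alpha)e_\alpha,\qquad\xi'_\alpha=\sd\,(u_{-\alpha}+\epsilon\sd\,u'_{-\alpha})e_\alpha,
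$$
$$
y=(1+\pi)(1+\epsilon\sd\,c),\qquad y_\alpha=(1+\alpha\vp)u'_\alpha-cu_\alpha.
$$
Using $\vp(\sd)=-\sd$, we find
\begin{equation}\label{eq:oneminus}
(1-\vp)\xi_\alpha=(y+\epsilon\sd\,y_\alpha)e_\alpha,\qquad(1-\vp)\xi'_\alpha=\sd\,(y+\epsilon\sd\,y_{-\alpha})e_\alpha.
\end{equation}
Both elements are killed by $\psi$, because $ye_\alpha=\alpha^{-1}(1+\pi)\vp(e_\alpha)$ and $\psi(y_{\pm\alpha})=0$.

Let $\xi$ be $\xi_\alpha$ or $\xi'_\alpha$. By (d), $\gamma-1$ is invertible on $(D_\alpha^I)^{\psi=0}$ when $\min I$ is large. So $\vp-1$ takes the cocycle $\gamma\mapsto\xi$ to a coboundary. Through (\ref{eq:ff}), $\xi$ therefore defines a class in $H^1(F,V\otimes{\mathcal B})$, which we also call $\xi$. Modulo $t$, the class $\xi_\alpha$ is invariant under $\Gal(F/\Qp)$ and $\xi'_\alpha$ is anti-invariant.

\medskip\noindent
{\it Step 3: the operator $j$.} Restrict coefficients to the circle $\ord X=x$. Choose $s$ with $sx$ in the $(-1)$-th gap, and put $I_m=[p^ms,p^{m+1}s]$. As $x$ is small, all our series converge on $I_m$ for $m\geq-2$. For $f\in D_\alpha^{I_m}$, let $[f]_m$ be the class of the cocycle $\gamma\mapsto f$ in $H^1(F,V\otimes B_{I_m}\hot A_x[t]/t^2)$.

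The scalar $(a(1+X))^{p-1}-1$ has valuation $x$, and $x_{-1}/x$ lies in $I_m$ only for $m=0$. So by (d), $\gamma-1$ is invertible on $(D_\alpha^{I_m})^{\psi=0}$ for $m\ne0$. It is invertible on all of $D_\alpha^{I_{-2}}$, because $p/s'>x$ for $s'\in I_{-2}$. From $\xi=\vp\xi+(1-\vp)\xi$ we conclude that
$$
[\xi]_m=\vp^m[(1-\vp)\xi]_0\qquad(m\geq0).
$$
Hence the isomorphism (\ref{eq:iso}) for $I_0$ takes the class $\xi$ to $[(1-\vp)\xi]_0$.

Modulo $t$, the four classes $[(1+\pi)e_\alpha]_0$ and $[\sd(1+\pi)e_\alpha]_0$ are linearly independent. This follows from (b) and (c), since the first inclusion in (\ref{eq:cris}) induces an isomorphism on cohomology by Lemma \ref{lem:acyclic}(1). So the $\xi_\alpha$ and $\xi'_\alpha$ form a basis that differs from our fixed one by a meromorphic matrix.

By (b), we can define $g_\alpha$ by $[(y_\alpha-y_{-\alpha})e_\alpha]_0\equiv g_\alpha[(1+\pi)e_\alpha]_0\pmod t$. Then $g_\alpha=\pm\sqrt{-p}\,g$ for a single $g\in A_x$. On $I_0$ the operator $-j$ is multiplication by $\sd$. So (\ref{eq:oneminus}) gives
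$$
-j\xi_\alpha=\xi'_\alpha+\epsilon d\,g_\alpha\xi_\alpha,\qquad-j\xi'_\alpha=d\,\xi_\alpha-\epsilon d\,g_\alpha\xi'_\alpha.
$$
In this basis, the coefficient of $t$ in $j$ is therefore $g$ times an invertible diagonal meromorphic matrix. Returning to the fixed basis conjugates this coefficient and adds a meromorphic term. The operator $\vartheta$ is defined over $\Lambda_2$, and modulo $t$ it interchanges $H_1$ and $H_\varepsilon$. So $\sigma_1$ has the stated form.

\medskip\noindent
{\it Step 4: the function $g$.} The transform of $y_\alpha$ vanishes on $p\Zp$. On $\Zp^\times$ it equals
$$
\widehat{u'_\alpha}(z)-\widehat c(z+1)+\sum_{i\geq1}\frac{\alpha^i}{z+p^i}.
$$
So on $\Zp^\times$ the transform of $y_\alpha-y_{-\alpha}$ is $\sum_{k\in\Z}c_kz^k$, where
$$
c_k=\frac{2\alpha(-p)^k}{p^{2k}-\alpha^2},\qquad c_{-k-1}=\frac{2\alpha(-p)^k}{1-\alpha^2p^{2k}}\qquad(k\geq0).
$$
Throughout the disc we have $\ord c_0=1/2$, and $\ord c_k=|k|-1/2$ for $k\neq0$.

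The series $f_k=(\gamma-a^{-k-1})^{-1}(1+\pi)$ are killed by $\psi$. By (d), they have coefficients in $\Zp$ and are uniformly bounded in $R^{I_0}$. By (a), $\widehat f_k=\kappa_kz^k$ on $\Zp^\times$ for some $\kappa_k\in\Zp$. This constant is a unit. Otherwise $f_k$ would have no pole modulo $p$, and by (b) the element $\gamma-a^{-k-1}$ would be a unit of $\Fp[[\Gamma]]$.

Now $y_\alpha-y_{-\alpha}-\sum c_k\kappa_k^{-1}f_k$ lies in $(R^+)^{\psi=0}\hot\mathcal B$. On the classes $[fe_\alpha]_0$ modulo $t$, applying $\gamma$ to $f$ multiplies by $a^{-1}(1+X)^{-1}$. So, up to a function holomorphic on the disc,
$$
g_\alpha=\sum_{k\in\Z}\frac{a\,c_k\kappa_k^{-1}}{(1+X)^{-1}-a^{-k}}.
$$
Its principal part is therefore
$$
\sum_{k\in(p-1)\Z}\frac{\rho_k}{X-X_k},\qquad X_k=a^k-1,\quad\ord\rho_k=\ord c_k.
$$
By the Cauchy--Binet formula, the leading $m\times m$ Hankel minor is the sum, over the $m$-element subsets $S$ of $(p-1)\Z$, of
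$$
\prod_{k\in S}\rho_k\prod_{k<l\text{ in }S}(X_k-X_l)^2.
$$
Let $m$ be odd. The first product has its least valuation only for the set of $m$ consecutive elements centered at $0$. Since $\ord(X_k-X_l)=1+\ord(k-l)$, consecutive elements also minimize the valuation of the second product. So a single term dominates, and the minor has valuation $O(m^2)$. By Lemma \ref{lem:hankel}(1), $g$ is not subquadratic.
\end{proof}

\subsection{From local to global}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Take the complexes of section \ref{sub:coh} over $\Lambda_2$. Since $E(F)[p]=0$, we may assume that $P^0=0$ and that the complexes at the two primes $w,\bar w$ above $p$ are concentrated in degree one. The space $S_t^\pm$ attached to $\eta_t$ is then the kernel of the matrix
$$
\Xi^\pm(t)=\big(\partial,\ (1\mp\sigma_w(t))\loc_w,\ (1\mp\sigma_{\bar w}(t))\loc_{\bar w}\big).
$$

This kernel is non-zero for every $t$. Indeed, let $K^+$ be the real quadratic subfield of $K$. Each layer of the tower is dihedral over $K^+$ and unramified over $K$ outside $p$. The primes above $p$ split in $K/K^+$, and the Selmer corank over $K$ is odd. Under exactly these conditions, Mazur and Rubin \cite[Theorem B]{MR} show that every character of every layer has odd Selmer rank. So $r^+$ and $r^-$ are odd.

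At $t=0$, the space $S^\pm_0$ is the sum of the corresponding spaces over $K'$ for $E$ and for its twist $E^\varepsilon$ by $K^+$. By Remark \ref{rem:IP}, $\sigma_0$ is rational. By the same remark, each summand is the kernel of a matrix over $\Lambda$ whose kernel at $X=0$ is the $\Qp$-Selmer group over $K'$. That group is zero for $E$. For $E^\varepsilon$ it is spanned by a point of infinite order, which has non-zero image at $w$. Since kernels can only grow under specialization, $S_0^\pm$ is a line and $\loc_w$ embeds it in $H_\varepsilon^\dagger$.

Apply Cramer's rule to a non-zero minor of $\Xi^\pm(0)$ of maximal size, and then apply $\loc_w$. We obtain vectors $y^\pm(t)$, whose entries are polynomials in those of $\partial$, $\loc$ and $\sigma(t)$, which span $\loc_wS_t^\pm$ for small $t$. The vectors $y^+(0)$ and $y^-(0)$ are rational and lie in different eigenspaces of $\sigma_0$. So they form a basis of $H_\varepsilon^\dagger$. Choose $x$ as in Proposition \ref{prop:derivative}, and such that the determinant of this basis is a unit of $A_x$. For large $N$ and $t\in p^N\Zp$, the plane $\loc_w(S_t^++S_t^-)$ is then the graph of a $2\times2$ matrix
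$$
G(t)=G_1t+G_2t^2+\cdots
$$
over $\mathcal A$, mapping the $H_\varepsilon$-coordinates to the $H_1$-coordinates.

Differentiate $\sigma(t)y^+(t)=y^+(t)$ at $t=0$, and project to $H_1$. This gives
$$
(1-\sigma_0)G_1y^+(0)=g\cdot\Omega y^+(0)+(\text{a meromorphic vector}),\qquad\Omega y^+(0)\neq0.
$$
After clearing denominators, Lemma \ref{lem:hankel}(3) shows that some entry of $G_1$ is not subquadratic. Let $f(t)=f_1t+\cdots$ be the corresponding entry of $G(t)$, and rescale $t$ so that ${\mathcal A}=A_x\langle t\rangle$. By Lemma \ref{lem:hankel}(1), for infinitely many $m$ there is a Hankel minor of $f_1$ of size $m$ and valuation $O(m^2)$. The same minor of $f(t)$ has the form
$$
\Delta_m(t)=t^m\Delta_m^*(t),\qquad\Delta^*_m\in\Qp\langle t\rangle,
$$
where $\ord\Delta_m^*(0)=O(m^2)$ and all coefficients of $\Delta_m^*$ have valuation at least $-O(m)$.

For $t\in\Zp$, some non-zero polynomial multiple of $f(t)$ lies in $\Aout$. So Lemma \ref{lem:hankel}(3) lets us compare $f(t)\in A_x$ with the graph coordinate in $\Ed$ that it represents. If $S_t^++S_t^-$ is rational, then $h_{f(t)}(r)=O(r)$. If it is defined over $\Esq$, then $f(t)$ is subquadratic. In the rational case $\Delta_m(t)=0$ for all large $m$, and this happens for only countably many $t$.

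Finally, the Newton polygon shows that $\Delta^*_m$ has $O(m^2)$ zeros $\zeta$ with $\ord\zeta\geq1$. For $t\in p\Zp$ we have
$$
\ord\Delta_m(t)\leq m\ord t+\ord\Delta_m^*(0)+\sum_\zeta\ord(t-\zeta).
$$
The mean of $\ord(t-\zeta)$ over $p\Zp$ is bounded independently of $\zeta$. So the functions $m^{-2}\ord\Delta_m(t)$ are bounded below and have bounded mean. By Fatou's lemma, for almost every $t$ there is a $C_t$ such that $\ord\Delta_m(t)\leq C_tm^2$ for infinitely many $m$. By Lemma \ref{lem:hankel}(1), $f(t)$ is then not subquadratic. Theorem \ref{thm:growth}(3) now gives the result, with $N+1$ in place of $N$.
\end{proof}

\end{document}
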